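\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\vep}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tv}{d_{\mathrm{TV}}}

\title[First Betti numbers and $\Z_p^r$-actions]{First Betti numbers and
$\Z_p^r$-actions in nonnegative curvature.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{nonnegative curvature, Betti numbers, finite group actions, heat kernel.}
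\thanks{2020 {\it Mathematics Subject Classification.} Primary 53C20, 57S17;
Secondary 58J35, 94A17.}

\begin{document}

\begin{abstract}
Let $p$ be a prime with $\log p\ge 6000\log^2(4n+8)$. We show that if $\Z_p^r$
acts effectively by isometries on a closed connected $n$-manifold of nonnegative
sectional curvature, then $r\le n$. For the same primes we obtain the sharp bound
$b_1(M;\Z_p)\le n$, predicted by Gromov's conjecture on Betti numbers, for all
$n$-manifolds of nonnegative or almost nonnegative sectional curvature. This bound
was known for $p$ larger than an unspecified function of $n$.
\end{abstract}

\maketitle

\section*{Introduction}

A closed Riemannian $n$-manifold $M$ of nonnegative Ricci curvature satisfies
$b_1(M;\R)\le n$, since by Bochner's formula its harmonic $1$-forms are parallel.
Differential forms say nothing about torsion. Nevertheless, Gromov \cite{Gr2}
proved that if the sectional curvature is nonnegative, then the Betti numbers over
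any field are bounded in terms of $n$, and he suggested that the torus is extremal.
When this conjecture is read degree by degree, its first case is the inequality
\begin{equation}\tag{$*$}
b_1(M;\Z_p)\le n .
\end{equation}

Gromov's short basis argument \cite{Gr1} gives, for every prime $p$, a bound that
is exponential in $n$. Fukaya and Yamaguchi \cite{FY} obtained $(*)$ for almost
nonnegatively curved manifolds when $p$ exceeds some constant depending on $n$.
This also follows from the theorem of Kapovitch and Wilking \cite{KW}, which
requires only a bound on the Ricci curvature (see also \cite{KPT}). These proofs
go by contradiction and Gromov--Hausdorff compactness, and give no value for the
constant.

In this paper we consider the question of how large $p$ has to be. We shall prove
$(*)$ for all primes
$$p\ \ge\ p(n):=\exp\big(6000\log^2(4n+8)\big),$$
thus for $p\ge n^{C\log n}$ with $C$ an absolute constant. We do not prove it for
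the primes below $p(n)$, where the conjecture remains open. Note that a volume
estimate of the form $p^r\le (Cp)^n$ implies $r\le n$ only when $p>C^n$. To go
below the exponential range we need estimates that lose, in total, less than one
dimension.

The main result, Theorem \ref{main}, concerns isometric actions of $G=\Z_p^r$,
free or not, on a manifold $X$. In Section 2 we use the heat kernel to attach to
each quotient $X/K$, $K\subset G$, and to each scale, a number in $[0,n]$ that
plays the role of a dimension, and we show that it decreases as the scale grows.
We also show that the displacement of the elements of $G$ is the same, up to a
polynomial factor, at most points of $X$. In Section 3 we prove that a subquotient
of $G$ of rank $m$ accounts for $m$ dimensions, up to a small error, at any scale
where it looks like a fine lattice. The subquotients that fail to do so account
for many more, and Theorem \ref{main} follows by balancing the two contributions.

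In the last section we specialize to deck transformations and deduce $(*)$.

\section{Preliminaries}

Throughout, $p$ is an odd prime and $\Z_p=\Z/p\Z$. Until Theorem \ref{main}, $X$
is a closed connected Riemannian manifold of dimension $n\ge2$ with
$$\diam X=1,\qquad \sec\ge -1/p .$$
All integrals over $X$ are taken with respect to the Riemannian measure,
normalized to have total mass one.

\subsubsection*{Comparison estimates}
For this material we refer to \cite{Pe}. Since $\coth 1<2$, the Hessian of
$\frac12 d(a,\cdot)^2$ is at most $2$ in the barrier sense, for any $a\in X$.
Call $u\in T_xX$ {\em minimizing} if $d(x,\exp u)=|u|$. For such a $u$ and any
$v\in T_xX$, the Hessian bound and the first variation formula give
\begin{equation}\label{hinge}
d(\exp u,\exp v)^2\le |u|^2-2\langle u,v\rangle+2|v|^2 .
\end{equation}
Taking traces we get $\Delta\, d(a,\cdot)^2\le 4n$, also as distributions. In polar
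coordinates this says that the Jacobian $J$ of $\exp_x$ satisfies
\begin{equation}\label{jac}
J(\theta u)\ge \theta^{\,n}J(u)\qquad\text{for $u$ minimizing and }0<\theta\le1 .
\end{equation}

\subsubsection*{The heat kernel}
Let $q_t(x,y)$ be the kernel of $P_t=e^{t\Delta}$. It is smooth, positive,
symmetric and invariant under isometries. By the bound on the Laplacian,
\begin{equation}\label{moment}
\int d(x,y)^2q_t(x,y)\,dy\le 4nt .
\end{equation}
We have $\Ric\ge-\rho$ with $\rho=n/p$. Put $\alpha(t)=(1-e^{-2\rho t})/\rho$ and
$\beta(t)=(e^{2\rho t}-1)/\rho$, so that $\alpha'/\alpha=2/\beta$. The local
Poincar\'e inequalities (\cite{BGL}, Theorem 4.7.2) state that, for smooth $f$,
\begin{equation}\label{poincare}
\alpha(t)\,|\nabla P_tf|^2\ \le\ P_t(f^2)-(P_tf)^2\ \le\ \beta(t)\,P_t(|\nabla f|^2).
\end{equation}
Set $t_*=p/(8n^2)$. Since $\alpha(t)\ge 2t(1-\rho t)$, we have
\begin{equation}\label{alpha}
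\alpha(t)\ge t\quad\text{and}\quad \frac{2t}{\alpha(t)}\le 1+\frac1{4n}
\qquad\text{for }0<t\le t_* .
\end{equation}
Applying the first inequality in (\ref{poincare}) to functions with $|f|\le1$ we get
\begin{equation}\label{lone}
\int|q_t(x,y)-q_t(x',y)|\,dy\le d(x,x')/\sqrt t\qquad\text{for }0<t\le t_* .
\end{equation}

\subsubsection*{Entropy}
We write $H$ for the Shannon entropy, with natural logarithms, and $\tv$ for the
total variation distance (see \cite{CT}). Given $\lambda>0$, the function
$\phi(\theta)=\lambda\theta+2\sqrt\theta$ is increasing and concave. The binary
entropy function is at most $2\sqrt\theta$, so Fano's inequality takes the following
form. Suppose that, given $Y$, the variable $Z$ has at most $e^\lambda$ possible
values, and that $Z$ agrees with a function of $Y$ with probability at least
$1-\theta$. Then
\begin{equation}\label{fano}
H(Z\,|\,Y)\le\phi(\theta).
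\end{equation}
Using an optimal coupling it follows that, for probability measures $\mu,\nu$ on a
set with at most $e^\lambda$ elements,
\begin{equation}\label{cont}
|H(\mu)-H(\nu)|\le\phi\big(\tv(\mu,\nu)\big).
\end{equation}
If $A_1,A_2$ are independent random vectors in $\R^m$ with bounded, compactly
supported densities, the entropy power inequality of Shannon and Stam (\cite{CT},
Theorem 17.7.3) implies that the differential entropy $h$ satisfies
\begin{equation}\label{epi}
h(A_1+A_2)\ge\tfrac12\big(h(A_1)+h(A_2)\big)+\tfrac m2\log2 .
\end{equation}

\subsubsection*{Norms and characters}
We write $G=\Z_p^r$ additively, and $\rk$ denotes dimension over $\Z_p$. A
{\em norm} on $G$ is a nonnegative function, vanishing only at $0$, with $|-g|=|g|$
and $|g+g'|\le|g|+|g'|$. A {\em subquotient} $Q=K/K'$ is given by a pair of subgroups
$K'\subset K\subset G$. It inherits a norm, by minimizing over each coset.
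Subgroups and quotients of $Q$ will be regarded as subquotients of $G$. We say that
a character $\chi:Q\to\R/\Z$ is {\em $L$-small} if
$$\|\chi(g)\|\le |g|/L\qquad\text{for all }g\in Q,$$
where $\|\cdot\|$ is the distance to $0$ in $\R/\Z$.

\section{Entropy and displacement for $\Z_p^r$-actions.}

In this section $G=\Z_p^r$ acts effectively on $X$ by isometries. The points with
nontrivial stabilizer lie in finitely many proper submanifolds, hence they form a
null set. For a subgroup $K\subset G$ we put
$$q^K_t(x,y)=\sum_{g\in K}q_t(x,gy),\qquad
h_K(t)=-\iint q_t(x,y)\log q_t^K(x,y)\,dx\,dy,$$
and $\delta_K(t)=\alpha(t)\,h_K'(t)$. One should think of $\delta_K(t)$ as the
dimension of $X/K$ at the scale $\sqrt t$.

\begin{prop}\label{mono}
The function $\delta_K$ is nonincreasing and takes values in $[0,n]$. If
$K'\subset K$ then $\delta_{K'}\ge\delta_K$.
\end{prop}

\begin{proof}
Let $q=q^K_t/|K|$. This function solves the heat equation in each variable, and it
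is a $K$-invariant probability density in $y$. Any $K$-invariant function has the
same integral against $q(x,\cdot)$ and against $q_t(x,\cdot)$. Thus
$h_K=-\iint q\log q-\log|K|$ and, using the heat equation in $x$,
$$h_K'(t)=\iint\frac{|\nabla_xq|^2}{q}\,dx\,dy .$$

Fix $x$ and a unit vector $e\in T_xX$. Let $A(y)$ be the derivative of $q(x,y)$ in
the direction $e$, and put $f=A/q$ and $j(t)=\int A^2/q\,dy$. It suffices to show
that $\alpha j$ is nonincreasing in $t$, is at most $1$, and does not increase when
$K$ is enlarged. Indeed, we may then sum over an orthonormal basis and integrate
in $x$.

The function $f$ is $K$-invariant and $\int fq\,dy=\int A\,dy=0$, so $j$ is the
variance of $f$ with respect to $q_t(x,\cdot)$. Since $A$ and $q$ solve the heat
equation in $y$,
$$j'=\int\big(2f\,\Delta A-f^2\Delta q\big)\,dy=-2\int|\nabla f|^2q\,dy
\le-\frac{2}{\beta}\,j ,$$
by the second inequality in (\ref{poincare}). Hence $(\alpha j)'\le0$. Next, regard
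$f$ as a fixed function on $X$. Then $j=\int fA\,dy$ is the derivative of $P_tf$ at
$x$ in the direction $e$, so the first inequality in (\ref{poincare}) gives
$\alpha j^2\le j$, that is, $\alpha j\le 1$.

Finally, the pair $(A,q)$ for $K$ is an average of translates, in the variable $y$,
of the corresponding pair for $K'$. The last assertion thus follows from the
convexity of $(A,q)\mapsto A^2/q$.
\end{proof}

For a subquotient $Q=K/K'$ we define
$$H_Q(t)=h_{K'}(t)-h_K(t).$$
This function is nonnegative, since $q^{K'}_t\le q^K_t$, and it is nondecreasing by
Proposition \ref{mono}. For any subgroup $S\subset Q$ we have
\begin{equation}\label{add}
H_Q=H_S+H_{Q/S}.
\end{equation}

\begin{cor}\label{budget}
Let $0=K_0\subset\dots\subset K_N=G$ be subgroups and $Q_j=K_j/K_{j-1}$. If
$0<t_1\le\dots\le t_N$, $T>0$ and $e^{2T}t_N\le t_*$, then
$$\sum_{j=1}^N\Big(H_{Q_j}(e^{2T}t_j)-H_{Q_j}(e^{-2T}t_j)\Big)\le 2T\,(n+\tfrac14).$$
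\end{cor}

\begin{proof}
By (\ref{alpha}), for $|\tau|\le T$ the derivative of $\sum_jH_{Q_j}(e^{2\tau}t_j)$
with respect to $\tau$ is at most
$$\big(1+\tfrac1{4n}\big)\sum_{j=1}^N
\big(\delta_{K_{j-1}}(e^{2\tau}t_j)-\delta_{K_j}(e^{2\tau}t_j)\big).$$
Since $\delta_{K_j}(e^{2\tau}t_{j+1})\le\delta_{K_j}(e^{2\tau}t_j)$, the last sum is
at most $\delta_{K_0}(e^{2\tau}t_1)\le n$.
\end{proof}

\begin{rem}
Entropies of the heat kernel on covering spaces go back to Kaimanovich \cite{Ka},
and monotonicity formulas under a Ricci bound to Ni \cite{Ni}. Proposition
\ref{mono} is an analogue of Stam's inequality for the Fisher information. The
deduction of concavity in the logarithm of the scale from a Poincar\'e inequality is
in the spirit of \cite{CFM}.
\end{rem}

For $x\in X$ and $g\in G$ we write $|g|_x=d(x,gx)$. As $G$ is abelian, $|\cdot|_x$
depends only on the orbit of $x$. It is a norm if $x$ has trivial stabilizer.

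\begin{prop}\label{homog}
Let $0<\eta<1$ and $\kappa=(4n/\eta)^2$. There are a norm $|\cdot|\le1$ on $G$ and a
$G$-invariant set $X_0\subset X$ of measure at least $1-\eta$, such that
$$\kappa^{-1}|g|\le|g|_x\le\kappa\,|g|\qquad\text{for all }x\in X_0,\ g\in G .$$
\end{prop}

\begin{proof}
Call a geodesic $\gamma:[0,1]\to X$ {\em $G$-minimal} if its length is the distance
between the orbits of its endpoints. This property passes to subsegments, to
translates and to the reversed geodesic. We first claim that, for such a $\gamma$,
\begin{equation}\label{spread}
|g|_{\gamma(1)}\le\theta^{-2}\,|g|_{\gamma(\theta)}\qquad
\text{for }g\in G,\ 0<\theta\le1 .
\end{equation}
The function $\psi(s)=|g|_{\gamma(s)}^2$ is Lipschitz. Fix $s\in(0,1)$ and a shortest
geodesic from $\gamma(s)$ to $g\gamma(s)$, parametrized on $[0,1]$. Let $v$ be its
initial velocity and $v'$ that of its reverse, so $|v|^2=|v'|^2=\psi(s)$. The vector
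$u=-s\gamma'(s)$ is minimizing, and $d(\gamma(0),g\gamma(s))\ge|u|$ by
$G$-minimality. Hence (\ref{hinge}) gives
$-\langle\gamma'(s),v\rangle\le\psi(s)/s$. In the same way
$-\langle(g\gamma)'(s),v'\rangle\le\psi(s)/s$. By the first variation formula,
$\psi'\le4\psi/s$ almost everywhere, and (\ref{spread}) follows.

Now let $\theta=\eta/(4n)$ and let $y$ have trivial stabilizer. Denote by $D$ the
compact set of those $v\in T_yX$ for which $s\mapsto\exp(sv)$ is $G$-minimal. The
translates of $\exp D$ cover $X$, so $|G|\int_DJ\ge1$, with $J$ normalized like the
measure. On the other hand, the map
$$G\times D\to X,\qquad (g,v)\mapsto g\exp\big((1-\theta)v\big),$$
is injective, because an interior point of a shortest geodesic from the set $Gy$ is
joined to $Gy$ by only one shortest geodesic. By (\ref{jac}), its image has measure
at least $(1-\theta)^{2n}\ge1-\eta/2$. If $x$ lies in the image, then (\ref{spread}),
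applied to the reversed geodesic, gives $|g|_y\le\kappa|g|_x$ for all $g$.

Thus the pairs $(x,y)$ with $|\cdot|_y\le\kappa|\cdot|_x$ form a closed set of
measure at least $1-\eta/2$. By symmetry, the pairs for which also
$|\cdot|_x\le\kappa|\cdot|_y$ have measure at least $1-\eta$. By Fubini's theorem we
may take $|\cdot|=|\cdot|_y$ for a suitable $y$ with trivial stabilizer.
\end{proof}

\begin{rem}
Inequality (\ref{spread}) is an instance of the Lipschitz estimate for the gradient
flow of a semiconcave function (see \cite{Pt}, and \cite{KPT} for its use in the
study of fundamental groups). It is the only step in the paper that needs a bound on
the sectional curvature, rather than on the Ricci curvature.
\end{rem}

\section{The rank of an isometric action.}

In this section we will bound from below the sum in Corollary \ref{budget}, for a
suitable chain of subgroups. The main result is Theorem \ref{main}. We begin with
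two lemmas that do not involve $X$. The first one is a variant of Bogolyubov's
argument (see \cite{TV}, Chapter 4).

\begin{lem}\label{bog}
Let $Q$ be a normed elementary abelian $p$-group with $\log|Q|\le\lambda$, where
$\lambda\ge1$. If $g\in Q$ lies in the kernel of every $L$-small character, then
$|g|\le7\lambda^2L$.
\end{lem}

\begin{proof}
Let $C_k=\{a\in Q:|a|\le kL/2\}$. There is an integer
$0\le k\le\lambda/\log\frac54\le\frac92\lambda$ with $|C_{k+1}|\le\frac54|C_k|$. Let
$\mu$ be the uniform probability measure on $C_k$. Its Fourier coefficients
$\hat\mu(\chi)$ are real.

If $\chi$ is not $L$-small, there is $a$ with $|a|<L\|\chi(a)\|$. Choose an integer
$i\ge1$ with $\frac14\le i\|\chi(a)\|\le\frac12$ and put $b=ia$. Then
$\|\chi(b)\|\ge\frac14$ and $|b|\le L/2$, so $C_k+b\subset C_{k+1}$. Therefore
$$\sqrt2\,|\hat\mu(\chi)|\le|1-e^{2\pi\sqrt{-1}\chi(b)}|\,|\hat\mu(\chi)|
\le\frac{|C_k\,\triangle\,(C_k+b)|}{|C_k|}\le\frac12,$$
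and $|\hat\mu(\chi)|<e^{-1}$.

Let $l$ be an even integer with $\lambda\le l\le3\lambda$. In the Fourier expansion
of $|Q|\,\mu^{*l}(g)$ the trivial character contributes $1$, and the other $L$-small
characters contribute nonnegative terms. Hence
$|Q|\,\mu^{*l}(g)\ge1-(|Q|-1)e^{-l}>0$. Thus $g$ is a sum of $l$ elements of $C_k$,
and $|g|\le lkL/2\le7\lambda^2L$.
\end{proof}

The second one is an entropy version of the discrete Brunn--Minkowski inequality
used in \cite{GT} (compare also \cite{Ta}).

\begin{lem}\label{depi}
Let $v_1,\dots,v_m\in\Z^m$ be linearly independent and let $V$ be uniformly
distributed on their $2^m$ subset sums. If $Y_1,Y_2$ are finitely supported random
vectors in $\Z^m$ and $Y_1,Y_2,V$ are independent, then
$$H(Y_1+Y_2+V)\ge\tfrac12\big(H(Y_1)+H(Y_2)\big)+\tfrac m2\log2 .$$
\end{lem}

\begin{proof}
Let $\Gamma$ be the lattice spanned by the $v_i$. Assume first that each $Y_i$ is
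supported on one coset of $\Gamma$. After translations and a change of coordinates,
we may suppose that $\Gamma=\Z^m$ and that $v_1,\dots,v_m$ is the canonical basis.
Let $U_1,U_2$ be independent and uniform on $[0,1)^m$, and put $A_i=Y_i+U_i$. Then
$h(A_i)=H(Y_i)$. The integer part of $A_1+A_2$ is distributed as $Y_1+Y_2+V$, and
its entropy is at least $h(A_1+A_2)$. So the assertion follows from (\ref{epi}).

In general, let $c_i$ be the class of $Y_i$ modulo $\Gamma$ and $Y=Y_1+Y_2+V$. Since
$Y$ determines $c_1+c_2$,
$$H(Y)\ge H(c_1+c_2)+H(Y\,|\,c_1,c_2).$$
The first term is at least $\frac12(H(c_1)+H(c_2))$. By the previous case, the second
is at least $\frac12\big(H(Y_1|c_1)+H(Y_2|c_2)\big)+\frac m2\log2$.
\end{proof}

We now assume, aiming at a contradiction, that $p\ge p(n)$ and that $G=\Z_p^r$, with
$r=n+1$, acts effectively on $X$ by isometries. Set
$$\ell=\log p,\qquad\lambda=r\ell,\qquad c=100\lambda,\qquad\eta=c^{-2},\qquad
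\vep=\frac1{20\lambda}.$$
We use this $\lambda$ in the definition of $\phi$, so that $\phi(4\eta)\le\vep$. We
fix the norm and the set $X_0$ given by Proposition \ref{homog}, and note that
$\kappa\le c^6$. Let $W$ be the power of $2$ with $c^{10}\le W<2c^{10}$, let
$w=\log W$, and let $\nu$ be the least integer with $2^\nu\ge2r+2$. The hypothesis on
$p$ will be used in the form
\begin{equation}\label{size}
48\,\nu\,w\le\ell .
\end{equation}
To check this, put $z=\log(4n+8)\ge2.7$. We have $\nu\le z/\log2$ and
$w\le11\log c\le11(z+3.3+\log\ell)$, so it suffices that
$762\,z\,(z+3.3+\log\ell)\le\ell$. For $\ell=6000z^2$ the left hand side is at most
$762z(2z+12)\le5000z^2$, and for larger $\ell$ it grows more slowly than $\ell$.

Since $\nu\ge3$, (\ref{size}) implies $16n^2\le W\le p^{1/144}$. In particular
\begin{equation}\label{times}
W^2\le p^{1/12}\le t_*/2 .
\end{equation}

The next lemma describes $H_Q$ at the scales where $Q$ is very sparse, where it is
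very small, and where it looks like a fine lattice.

\begin{lem}\label{regimes}
Let $Q=K/K'$ be a subquotient of $G$ of rank $m$ and let $0<t\le t_*/2$, $s=\sqrt t$.
\begin{enumerate}
\item[(i)] If all nonzero elements of $Q$ have norm at least $Ws$, then $H_Q(t)\le\vep$.
\item[(ii)] If all elements of $Q$ have norm at most $7\lambda^2s/W$, then
$H_Q(t)\ge m\ell-\vep$.
\item[(iii)] If $Q$ is generated by elements of norm at most $s/W$ and its
$Ws$-small characters separate points, then
$$H_Q(2t)-H_Q(t)\ge\tfrac m2\log2-2\vep .$$
\end{enumerate}
\end{lem}

\begin{proof}
We first express $H_Q$ as a conditional entropy. Let $(B_0,B_1,B_2)$ be a random
point of $X^3$ with density $q_t(x_0,x_1)q_t(x_1,x_2)$. Choose a measurable
fundamental domain $\Omega$ for $K$ and write $B_i=g_i\bar B_i$, with $g_i\in K$ and
$\bar B_i\in\Omega$. Put $\F=(\bar B_0,\bar B_1,\bar B_2)$. The joint density of $\F$,
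$g_1-g_0$ and $g_2-g_1$ at $(x_0,x_1,x_2,a_1,a_2)$ is
$$|K|\,q_t(x_0,a_1x_1)\,q_t(x_1,a_2x_2).$$
Let $Z_i\in Q$ be the class of $g_i-g_{i-1}$, and define probability measures on $Q$ by
$$\mu^t_{x,y}(g)=q^{K'}_t(x,gy)\big/q^K_t(x,y).$$
Given $\F$, the variables $Z_1,Z_2$ are independent and $Z_i$ has law
$\mu^t_{\bar B_{i-1},\bar B_i}$. Given $(\bar B_0,\bar B_2)$, the sum $Z_1+Z_2$ has
law $\mu^{2t}_{\bar B_0,\bar B_2}$. Since
$\mu^t_{\bar B_0,\bar B_1}(Z_1)=q_t^{K'}(B_0,B_1)/q_t^K(B_0,B_1)$, and similarly in
the other cases, we obtain
\begin{equation}\label{cond}
H(Z_1|\F)=H(Z_2|\F)=H_Q(t),\qquad H(Z_1+Z_2\,|\,\bar B_0,\bar B_2)=H_Q(2t).
\end{equation}

We need two estimates for these laws. Choose measurably $a_i\in K$ minimizing
$d(\bar B_{i-1},a_i\bar B_i)$, and let $\zeta_i\in Q$ be its class, which is a
function of $\F$. The element $g_i-g_{i-1}-a_i$ displaces $\bar B_i$ by at most
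$2d(B_{i-1},B_i)$. By (\ref{moment}) and Markov's inequality,
$d(B_{i-1},B_i)\le\sqrt{4n/\eta}\,s\le c^{3/2}s$ with probability at least $1-\eta$.
Also $\bar B_i\in X_0$ with probability at least $1-\eta$. As
$2\kappa c^{3/2}\le c^8$, we get
\begin{equation}\label{conc}
\PP\big(|Z_i-\zeta_i|>c^8s\big)\le2\eta .
\end{equation}
Next, let $\mu=\mu^t_{\bar B_0,\bar B_1}$ and let $a\in K$ be a representative of
least norm of $g\in Q$. By the triangle inequality, (\ref{lone}) and Proposition
\ref{homog},
\begin{equation}\label{smooth}
\E\,\tv\big(\mu,\mu(\cdot+g)\big)\le\frac12\iint|q_t(x,ay)-q_t(x,y)|\,dx\,dy
\le\eta+c^6|g|/s .
\end{equation}
The same final bound holds for $\mu=\mu^{2t}_{\bar B_0,\bar B_2}$.

In case (i), (\ref{conc}) shows that $Z_1=\zeta_1$ with probability at least
$1-2\eta$, so $H_Q(t)\le\phi(2\eta)\le\vep$ by (\ref{fano}).

In case (ii), the right hand side of (\ref{smooth}) is at most $2\eta$ for every $g$.
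Averaging over $g$, we see that the expected distance from $\mu$ to the uniform
measure is at most $2\eta$. The assertion follows from (\ref{cont}) and the concavity
of $\phi$.

In case (iii), choose $Ws$-small characters $\chi_1,\dots,\chi_m$ forming a basis of
the dual group, and a basis $e_1,\dots,e_m$ of $Q$ with $|e_i|\le s/W$. For $g\in Q$
let $\tilde g\in\Z^m\cap(-\frac p2,\frac p2)^m$ be the vector such that $\tilde g/p$
represents $(\chi_1(g),\dots,\chi_m(g))$. Then $g\mapsto\tilde g \bmod p$ is an
isomorphism onto $\Z_p^m$, and
$$\|\tilde g\|_\infty\le p\,|g|/(Ws).$$
The vectors $\tilde e_1,\dots,\tilde e_m$ are linearly independent, since they are so
modulo $p$. Let $I$ be a uniformly random subset of $\{1,\dots,m\}$, independent of
everything else, and put
$$Z_3=\sum_{i\in I}e_i,\qquad V=\sum_{i\in I}\tilde e_i,\qquad
Y_i=\widetilde{Z_i-\zeta_i}\ \ (i=1,2),\qquad Y=Y_1+Y_2+V .$$
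Applying Lemma \ref{depi} conditionally on $\F$ and using (\ref{cond}) we get
\begin{equation}\label{one}
H(Y|\F)\ge H_Q(t)+\tfrac m2\log2 .
\end{equation}

Now $\F$ and $Z=Z_1+Z_2+Z_3$ determine $Y$ modulo $p$. We have
$\|V\|_\infty\le mp/W^2$, so $\|Y\|_\infty<3p/2$, and this leaves at most
$3^m\le e^\lambda$ possibilities for $Y$. Moreover, by (\ref{conc}), with probability
at least $1-4\eta$,
$$\|Y\|_\infty\le p\,(2c^8/W+m/W^2)<p/2 ,$$
in which case $Y$ is determined by its residue. Thus, by (\ref{fano}),
\begin{equation}\label{two}
H(Y|\F)\le H(Z|\F)+\vep\le H(Z\,|\,\bar B_0,\bar B_2)+\vep .
\end{equation}
Finally, $|Z_3|\le ms/W$. So, by (\ref{smooth}) at time $2t$, the conditional laws of
$Z$ and of $Z_1+Z_2$ given $(\bar B_0,\bar B_2)$ are at expected distance at most
$2\eta$. By (\ref{cont}) and (\ref{cond}),
\begin{equation}\label{three}
H(Z\,|\,\bar B_0,\bar B_2)\le H_Q(2t)+\vep .
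\end{equation}
Combining (\ref{one}), (\ref{two}) and (\ref{three}) we obtain (iii).
\end{proof}

Different parts of $G$ may act at very different scales. We sort them by a filtration
of Harder--Narasimhan type, as is done for Euclidean lattices in \cite{Gy}.

\begin{lem}\label{chain}
There are subgroups $0=K_0\subsetneq\dots\subsetneq K_N=G$ and times
$0<t_1\le\dots\le t_N\le W^2$ such that $Q_j=K_j/K_{j-1}$ satisfies
\begin{equation}\label{balanced}
H_S(t_j)\le\tfrac\ell2\rk S\quad\text{and}\quad
H_{Q_j/S}(t_j)\ge\tfrac\ell2\rk(Q_j/S)
\end{equation}
for every $j$ and every subgroup $S\subset Q_j$.
\end{lem}

\begin{proof}
Say that $(K',t)$ is admissible if $H_{K/K'}(t)\le\frac\ell2\rk(K/K')$ for all
$K\supset K'$. By Lemma \ref{regimes}(i), $(0,t_0)$ is admissible for some small
$t_0>0$. Suppose that $(K_{j-1},t_{j-1})$ is admissible, $t_{j-1}\le W^2$ and
$K_{j-1}\ne G$. Since the norm is at most $1$, Lemma \ref{regimes}(ii) shows that
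$(K_{j-1},W^2)$ is not admissible. So there is a first time $t_j\in[t_{j-1},W^2]$ at
which
$$H_{K_j/K_{j-1}}(t_j)=\tfrac\ell2\rk(K_j/K_{j-1})$$
for some $K_j\supsetneq K_{j-1}$. By continuity $(K_{j-1},t_j)$ is admissible. Now
(\ref{add}) gives (\ref{balanced}), and it also shows that $(K_j,t_j)$ is admissible,
so we may continue.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $n\ge2$ and let $p$ be a prime with $\log p\ge6000\log^2(4n+8)$. Let $X$ be a
closed connected Riemannian $n$-manifold with $\sec\cdot(\diam X)^2\ge-1/p$. If
$\Z_p^r$ acts effectively on $X$ by isometries, then $r\le n$.
\end{thm}

\begin{proof}
Otherwise, rescaling the metric and passing to a subgroup, we are in the situation
considered above, with $r=n+1$. Take $Q_j$ and $t_j$ as in Lemma \ref{chain}, and put
$m_j=\rk Q_j$ and $s_j=\sqrt{t_j}$. For each integer $k\ge0$ define subgroups of $Q_j$:
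\begin{align*}
O_{j,k}&=\text{the subgroup generated by the elements of norm at most }W^{-k}s_j,\\
S_{j,k}&=\text{the common kernel of the $W^ks_j$-small characters}.
\end{align*}
As $k$ grows, $O_{j,k}$ decreases and $S_{j,k}$ increases. Set
$$a_{j,k}=\rk(Q_j/O_{j,k}),\qquad b_{j,k}=\rk S_{j,k},\qquad
d_k=\sum_{j=1}^N(a_{j,k}+b_{j,k}).$$
Thus $d_k$ is an integer with $0\le d_k\le2r$. We claim that
\begin{equation}\label{double}
d_{k+2}\ge2d_k+1\qquad\text{for }0\le k\le2\nu-2 .
\end{equation}
This gives $d_{2\nu}\ge2^\nu-1>2r$, which is the desired contradiction.

Fix such a $k$ and let $T=(k+1)w$. By (\ref{size}) we have $T+w\le\ell/24$. Hence, by
(\ref{times}), all the times $t_j^\pm=e^{\pm2T}t_j$ are at most $p^{1/12}\le t_*/2$.
For a subquotient $R$ of $Q_j$ we write
$$\partial(R)=H_R(t_j^+)-H_R(t_j^-).$$
This quantity is nonnegative, and it is additive in the sense of (\ref{add}). We fix
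$j$, drop it from the notation, and estimate $\partial$ on three kinds of subquotients.

\smallskip
(a) The nonzero elements of $Q/O_k$ have norm greater than $W^{-k}s=W\sqrt{t^-}$. By
Lemma \ref{regimes}(i), $H_{Q/O_k}(t^-)\le\vep$, while
$H_{Q/O_k}(t^+)\ge H_{Q/O_k}(t)\ge a_k\ell/2$ by (\ref{balanced}). Therefore
$$\partial(Q/O_k)\ge a_k\ell/3 ,$$
the case $a_k=0$ being trivial.

\smallskip
(b) By Lemma \ref{bog}, the elements of $S_k$ have norm at most
$7\lambda^2W^ks=7\lambda^2\sqrt{t^+}/W$. By Lemma \ref{regimes}(ii),
$H_{S_k}(t^+)\ge b_k\ell-\vep$, while $H_{S_k}(t^-)\le H_{S_k}(t)\le b_k\ell/2$ by
(\ref{balanced}). Therefore
$$\partial(S_k)\ge b_k\ell/3 .$$

\smallskip
(c) Write $O=O_{k+2}$, $S=S_{k+2}$, and let $R$ be either of the subquotients
$(O+S)/S$ and $O/(O\cap S)$. Then $\rk R\ge m-a_{k+2}-b_{k+2}$. The group $R$ is
generated by elements of norm at most $W^{-k-2}s=\sqrt{t^-}/W$. The $W^{k+2}s$-small
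characters of $Q$ induce $W^{k+2}s$-small characters of $R$ which separate its points,
and $W^{k+2}s=W\sqrt{t^+}$. Hence Lemma \ref{regimes}(iii) applies to $R$ at every
time in $[t^-,t^+]$. As $W$ is a power of $2$, we pass from $t^-$ to $t^+$ by doubling
exactly $4T/\log2$ times. Since $4\vep/\log2\le1/(2r)$, we obtain
$$\partial(R)\ge2T\Big(m-a_{k+2}-b_{k+2}-\frac1{2r}\Big).$$

\smallskip
If $a_k\ge b_k$ we use (a) and (c) along the chain
$0\subset O\cap S\subset O\subset O_k\subset Q$. If $a_k<b_k$ we use (b) and (c) along
the chain $0\subset S_k\subset S\subset O+S\subset Q$. In both cases
$$\partial(Q)\ge2T\Big(m-a_{k+2}-b_{k+2}-\frac1{2r}\Big)+(a_k+b_k)\frac\ell6 .$$
We now sum over the $N\le r$ values of $j$ and apply Corollary \ref{budget}:
$$2T\,(n+\tfrac14)\ \ge\ \sum_{j=1}^N\partial(Q_j)\ \ge\
2T\,(r-d_{k+2}-\tfrac12)+d_k\,\frac\ell6 .$$
Since $r=n+1$ and $\ell\ge24T$, this gives $d_{k+2}\ge2d_k+\frac14$. As the $d_k$ are
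integers, (\ref{double}) follows.
\end{proof}

\section{The first Betti number modulo $p$.}

In this last section we apply Theorem \ref{main} to coverings. Recall that, for $M$
connected, $b_1(M;\Z_p)$ is the dimension of $\operatorname{Hom}(\pi_1(M),\Z_p)$, and
that it equals the first Betti number over any field of characteristic $p$.

\begin{thm}\label{betti}
Let $n\ge2$, let $p\ge p(n)$ be a prime and let $M$ be a closed connected Riemannian
$n$-manifold with $\sec\cdot(\diam M)^2\ge-p^{-4}$. Then $b_1(M;\Z_p)\le n$.
\end{thm}

\begin{proof}
Otherwise $\pi_1(M)$ maps onto $G=\Z_p^{n+1}$. Let $X$ be the corresponding Riemannian
covering and $D=\diam M$. The group $\pi_1(M)$ is generated by loops of length at most
$2D$, and $n+1$ of these map to a basis of $G$. Hence every element of $G$ displaces
the base point of $X$ by at most $(n+1)(p-1)D$, and
$$\diam X\le(n+1)(p-1)D+2D\le(n+1)pD .$$
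Since $(n+1)^2\le p$, we get $\sec\cdot(\diam X)^2\ge-1/p$. This contradicts Theorem
\ref{main}.
\end{proof}

\begin{cor}
Let $n\ge2$ and let $M$ be a connected Riemannian $n$-manifold.
\begin{enumerate}
\item[(i)] If $M$ is complete and $\sec\ge0$, then $b_1(M;\Z_p)\le n$ for every prime
$p\ge p(n)$. Moreover, for such $p$, every finite $p$-subgroup of $\pi_1(M)$ is
generated by $n$ elements.
\item[(ii)] There is $\epsilon(n)>0$ such that, if $M$ is closed and
$\sec\cdot(\diam M)^2\ge-\epsilon(n)$, then $b_1(M;\Z_p)\le n$ for every prime
$p\ge p(n)$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) By the soul theorem \cite{CG}, $M$ is homotopy equivalent to a closed manifold of
nonnegative curvature and dimension at most $n$. As $p(n)$ is increasing, Theorem
\ref{betti} applies, the dimensions $0$ and $1$ being trivial. For the second
assertion, apply the first to the covering of $M$ associated to the subgroup and use
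Burnside's basis theorem.

(ii) By \cite{KW}, Corollary 2, there are $\epsilon_0(n)>0$ and $C(n)$ such that, if
$\Ric>-(n-1)$ and $\diam M\le\epsilon_0(n)$, then $\pi_1(M)$ has a subgroup of index
at most $C(n)$ generated by $n$ elements. If $p>C(n)$, a homomorphism to $\Z_p$ is
determined by its restriction to this subgroup. The primes $p(n)\le p\le C(n)$ are
covered by Theorem \ref{betti}. So any positive $\epsilon(n)$ smaller than
$\epsilon_0(n)^2$ and $C(n)^{-4}$ will do.
\end{proof}

\begin{exa}
The bound $n$ is attained in Theorems \ref{main} and \ref{betti}, for every $p$, by a
flat torus and its translations of order $p$. In almost nonnegative curvature there
are other extremal manifolds. For instance, the circle bundle over $T^2$ with Euler
number $p$ is almost flat and has first homology group $\Z^2\oplus\Z_p$ (see \cite{KW}
for the case of equality).

Some restriction on $p$ is necessary in Theorem \ref{main}. The maps $x\mapsto-x$ and
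$x\mapsto x+\frac12$ generate an action of $\Z_2^2$ on $\R/\Z$, so $\Z_2^{2n}$ acts
effectively by isometries on $\R^n/\Z^n$. This action is not free, and thus it does
not contradict $(*)$.
\end{exa}

\begin{thebibliography}{CFM}

\bibitem[BGL]{BGL} D. Bakry, I. Gentil, M. Ledoux, {\it Analysis and geometry of Markov
diffusion operators}, Grundlehren Math. Wiss. 348, Springer, 2014.

\bibitem[CG]{CG} J. Cheeger, D. Gromoll, {\it On the structure of complete manifolds of
nonnegative curvature}, Ann. of Math. {\bf 96} (1972), 413--443.

\bibitem[CFM]{CFM} D. Cordero-Erausquin, M. Fradelizi, B. Maurey, {\it The (B)
conjecture for the Gaussian measure of dilates of symmetric convex sets and related
problems}, J. Funct. Anal. {\bf 214} (2004), 410--427.

\bibitem[CT]{CT} T. Cover, J. Thomas, {\it Elements of information theory}, 2nd ed.,
Wiley, 2006.

\bibitem[FY]{FY} K. Fukaya, T. Yamaguchi, {\it The fundamental groups of almost
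nonnegatively curved manifolds}, Ann. of Math. {\bf 136} (1992), 253--333.

\bibitem[Gy]{Gy} D. Grayson, {\it Reduction theory using semistability}, Comment. Math.
Helv. {\bf 59} (1984), 600--634.

\bibitem[GT]{GT} B. Green, T. Tao, {\it Compressions, convex geometry and the
Freiman--Bilu theorem}, Q. J. Math. {\bf 57} (2006), 495--504.

\bibitem[Gr1]{Gr1} M. Gromov, {\it Almost flat manifolds}, J. Differential Geom.
{\bf 13} (1978), 231--241.

\bibitem[Gr2]{Gr2} M. Gromov, {\it Curvature, diameter and Betti numbers}, Comment.
Math. Helv. {\bf 56} (1981), 179--195.

\bibitem[Ka]{Ka} V. Kaimanovich, {\it Brownian motion and harmonic functions on
covering manifolds. An entropy approach}, Soviet Math. Dokl. {\bf 33} (1986), 812--816.

\bibitem[KPT]{KPT} V. Kapovitch, A. Petrunin, W. Tuschmann, {\it Nilpotency, almost
nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math.
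{\bf 171} (2010), 343--373.

\bibitem[KW]{KW} V. Kapovitch, B. Wilking, {\it Structure of fundamental groups of
manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[Ni]{Ni} L. Ni, {\it The entropy formula for linear heat equation}, J. Geom.
Anal. {\bf 14} (2004), 87--100.

\bibitem[Pe]{Pe} P. Petersen, {\it Riemannian geometry}, 3rd ed., Springer, 2016.

\bibitem[Pt]{Pt} A. Petrunin, {\it Semiconcave functions in Alexandrov's geometry},
Surveys in Differential Geometry XI, Int. Press, 2007, 137--201.

\bibitem[Ta]{Ta} T. Tao, {\it Sumset and inverse sumset theory for Shannon entropy},
Combin. Probab. Comput. {\bf 19} (2010), 603--639.

\bibitem[TV]{TV} T. Tao, V. Vu, {\it Additive combinatorics}, Cambridge Univ. Press, 2006.

\end{thebibliography}

\end{document}
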